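\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.8in]{geometry}
\usepackage{hyperref}

\newcommand{\MZ}{\mathbb Z}
\newcommand{\MP}{\mathbf P}
\newcommand{\ME}{\mathbf E}
\newcommand{\CL}{\mathcal L}
\newcommand{\CE}{\mathcal E}
\newcommand{\CD}{\mathcal D}
\newcommand{\CV}{\mathcal V}
\newcommand{\CN}{\mathcal N}
\newcommand{\CA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ol}{\overline}
\newcommand{\md}{\mathrm d}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
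\newtheorem{lemma}[thm]{Lemma}
\newtheorem{open}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{exm}{Example}

\begin{document}

\title[Cutoff for the Zero-Range Process]{Cutoff for the Zero-Range Process\\ on Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Zero-range process, Jackson network, cutoff, product measure, stochastic domination, logarithmic Sobolev inequality}
\subjclass[2020]{Primary 60K35, secondary 60J27, 60K25, 82C22}

\begin{abstract}
In the constant-rate zero-range process, each occupied vertex of a graph sends a particle to a random neighbor at rate one. Its mixing time was known on the cycle and on the complete graph. We prove cutoff on all vertex-transitive graphs of bounded degree, in particular on tori of every dimension. With $N$ vertices and $\rho N$ particles, it occurs at time $(\rho+\rho^2/2)\thit+\frac12(1+\rho)^2\trel\log N$, where $\thit$ and $\trel$ are the average hitting time and the relaxation time of one random walk. For unbounded degrees, the same holds whenever one of the two terms dominates.
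\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definitions}
Take a connected vertex-transitive graph with vertex set $V$, $|V|=N$. Let $P$ be the transition matrix of its simple random walk, and let $\Delta:=P-I$. A {\it configuration} is a vector $\eta\in\MZ_+^V$, and $\Omega_m$ is the set of configurations with $m$ particles. Put $g_x:=1(\eta_x>0)$.

\begin{defn}
The {\it constant-rate zero-range process} is the Markov chain $(\eta(t),\,t\ge0)$ on $\Omega_m$ with generator
$$
\CL F(\eta)=\sum_{x,y\in V}g_xP(x,y)\left[F(\eta-\de_x+\de_y)-F(\eta)\right].
$$
\end{defn}

This is a closed network of identical single-server queues. It is reversible with respect to the uniform distribution $\pi$ on $\Omega_m$. We always consider a sequence of such systems, in which $N\to\infty$ and the {\it density} $\rho:=m/N$ stays in a compact subset of $(0,\infty)$.

\begin{defn}
The {\it mixing time} $\tmix(\eps)$ is the first time at which, for every initial configuration, the law of $\eta(t)$ is within total variation distance $\eps$ of $\pi$. There is {\it cutoff at time} $T$ if $\tmix(\eps)/T\to1$ for every $\eps\in(0,1)$.
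\end{defn}

Let $0=\la_0<\la_1\le\ldots\le\la_{N-1}$ be the eigenvalues of $-\Delta$, and let
$$
\trel:=\la_1^{-1},\qquad \thit:=\sum_{j\ge1}\la_j^{-1}.
$$
The second quantity is the mean time for the walk to hit a given vertex from a uniform starting point, see \cite{AF}. Our aim is to establish cutoff at time $T_1+T_2$, where
\begin{equation}\label{eq:T}
T_1:=\Bigl(\rho+\frac{\rho^2}2\Bigr)\thit,\qquad T_2:=\frac{(1+\rho)^2}2\,\trel\log N.
\end{equation}
Informally, a pile containing all particles needs time $T_1$ to dissolve. It leaves behind a density wave, which needs time $T_2$ to fall below the equilibrium noise.

\subsection{Notation}
Sums over $V$ are not normalized: $\ip uv:=\sum_xu_xv_x$ and $\|u\|^2:=\ip uu$. The average of $u$ is $\ol u$, and $\osc u:=\max u-\min u$. Let $\CE(u,v):=\ip u{-\Delta v}$ and $\CE(u):=\CE(u,u)$. The matrix $Z$ inverts $-\Delta$ on functions with zero sum and vanishes on constants. Put $Z_x:=Z\de_x$. By transitivity, $G:=Z(x,x)=\thit/N$ for all $x$. We abbreviate
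$$
\ga:=\la_1,\quad R:=\frac{\thit}{\trel},\quad \ka:=\frac NR=\frac{\trel}G,\quad \ell:=\log N,\quad n:=N-1,\quad d(x,y):=G-Z(x,y).
$$
The {\it potential} and the {\it energy} of a vector $\eta$ are $W:=Z\eta$ and $Q(\eta):=\ip\eta{Z\eta}=\CE(W)$. On $\Omega_m$ we have $-\Delta W=\eta-\rho$ and $Q\le m^2G$. Elementary properties of $Z$ are listed in Lemma~\ref{lemma:green} and are used freely.

The geometric law with parameter $v$ gives mass $(1-v)v^j$ to $j\in\MZ_+$. Let $\nu$ be the product of geometric laws with parameter $\phi:=\rho/(1+\rho)$. Then $\pi=\nu(\cdot\mid\Omega_m)$ and $\nu(\Omega_m)\ge cN^{-1/2}$. Positive constants $c,C$ may change from line to line and do not depend on $N$, which is assumed large. An event holds {\it with high probability} (w.h.p.) if its probability tends to one.

\subsection{Comparison with known results}

\subsubsection{The complete graph and the cycle}
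Merle and Salez \cite{MS} proved cutoff on the complete graph at time $(\rho+\rho^2/2)N$. This was extended to other jump rates, on the same graph, in \cite{HS2,Tran}. On the cycle, our process is the gap process of an exclusion process, for which cutoff is due to Lacoin \cite{Lacoin}. These two cases exhibit $T_1$ alone and $T_2$ alone, respectively.

\subsubsection{Other graphs}
Morris \cite{Morris} found the order of the spectral gap on tori, and Hermon and Salez \cite{HS1} treated general geometries. Since $\log|\Omega_m|$ is of order $N$, this gives $\tmix(\eps)=O(N\trel)$. To our knowledge, both cutoff and the order of the mixing time were open on $\MZ_L^d$ for every $d\ge2$.

\subsubsection{The exclusion process}
Cutoff for symmetric exclusion on tori and on many other graphs was recently proved by Hermon, Kozma and Salez \cite{HKS}; see also \cite{Chen}. That process is self-dual, and its mean density solves a linear equation. Neither is true here, and the term $T_1$ has no counterpart for exclusion.

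\subsection{Motivation and historical review}
The model and its product-form stationary laws go back to \cite{Jackson,Spitzer}. Our starting point is the treatment of gaps between competing Brownian particles by Sarantsev \cite{Sar}, which builds on \cite{ST}. There, product laws are indexed by solutions of a linear difference equation. Boundary data are tuned to produce the desired solution, and monotone comparison transfers information to the system of interest. We regard a large pile at a vertex $o$ as a boundary. The equation becomes $\Delta v=\mathrm{const}$ outside $o$, and we let the constant move with time. One speed gives a product law which dominates the process, and another gives a product law which tracks it. Used as test functions, the same solutions yield exact martingales, which identify $T_1$ for all initial conditions.

Several other ideas are borrowed. Transient stochastic bounds for Jackson networks appear in \cite{Massey}, and quadratic test functions for networks in \cite{KK}. Comparison with a moving product law is a pathwise form of Yau's relative entropy method \cite{Yau}. Writing the Dirichlet form through one extra particle comes from \cite{HS1}. We use the two-scale decomposition of entropy \cite{LY,GOVW}, with blocks obtained by correlated sampling \cite{KT}. The passage from bounded entropy to mixing is as in \cite{Salez}. The lower bound adapts Wilson's method \cite{Wilson} to an approximate eigenfunction.

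\subsection{Organization of the paper}
In Section 2 we state the basic estimates. The cutoff theorem and examples follow in Section 3. Everything is proved in Section 4, apart from three auxiliary lemmata which are left to the Appendix.

\section{Product Laws, Martingales, and Entropy Inequalities}

\subsection{Product laws with a reservoir}
Fix $o\in V$. The {\it open network} is the chain on $\MZ_+^{V\setminus\{o\}}$ obtained by setting $g_o\equiv1$ and ignoring $\eta_o$. Take a function $v=v(t)$ on $V$, smooth in $t$, with $v_o=1$ and $0<v_x<1$ for $x\ne o$. Let $\nu_t$ be the product of geometric laws with parameters $v_x(t)$, $x\ne o$, and let
$$
U_t(\eta):=\sum_{x\ne o}\frac1{v_x}\Bigl[(\Delta v)_x(g_x-v_x)-\dot v_x\Bigl(\eta_x-\frac{v_x}{1-v_x}\Bigr)\Bigr].
$$

\begin{lemma}\label{lemma:product}
Start the open network from $\nu_0$.

(a) For every set $E$ and every $b$, we have $\MP\bigl(\eta(t)\in E,\ \int_0^tU_s(\eta(s))\,\md s\le b\bigr)\le e^b\nu_t(E)$.

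(b) If $\dot v=(1-v)\Delta v\ge0$ outside $o$, then $\eta(t)$ is stochastically dominated by $\nu_t$.
\end{lemma}

\begin{exm}\label{exm:h}
The function $h:=1-Z_o/G$ satisfies $h_o=0$, $\ol h=1$, and $\Delta h=-1/\thit$ outside $o$. Take $v=1-h/r(t)$ with $r(t)>\max h$. Then (b) applies if $\dot r=1/\thit$. We shall use (a) with $\dot r=1/(r\thit)$.
\end{exm}

\subsection{Dissolution of piles}
Let $\alpha:=(m+n)/n$, and define functions on $\Omega_m$ by
$$
\Phi_z:=\alpha W_z-\frac Q{2n},\qquad z\in V.
$$

\begin{lemma}\label{lemma:Phi}
(a) We have $\CL W_z=\ol g-g_z$ and $\CL\Phi_z=-1+\alpha(1-g_z)$.

(b) The change $J(x,y)$ of $W_z$ or of $\Phi_z$ under a jump from $x$ to $y$ satisfies $|J(x,y)|\le Cd(x,y)$ and $\sum_{x,y}g_xP(x,y)J(x,y)^2\le CG$.

(c) The maximum of $\Phi_z$ is attained at $m\de_z$, and equals $T_*:=Gm(m+2n)/(2n)\sim T_1$.
\end{lemma}

Thus $\Phi_z$ counts down at unit speed while $z$ is occupied. This leads to the following bound.

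\begin{lemma}\label{lemma:dissolve}
For each $\eps>0$ there is a constant $C_\eps$ such that, for all initial configurations and all $t\ge(1+\eps)T_1$,
$$
\MP\bigl(\osc W(t)>C_\eps\trel\log(R\ell)\bigr)\le C_\eps\ell^{-4}.
$$
\end{lemma}

\subsection{Entropy inequalities}
For a probability measure $\mu=f\pi$, let $\Ent(f):=\pi(f\log f)$ and $\CD(f):=-\pi(\sqrt f\,\CL\sqrt f)$.

\begin{lemma}\label{lemma:crude}
For every $a\ge0$, we have $\Ent(f)\le C(\trel+a)\CD(f)+CN\mu(\osc W>a)+C$.
\end{lemma}

Near equilibrium we need the sharp constant. Let $\si:=\trel+\thit/\ell$. Then $\si\ell$ is of order $T_1+T_2$, and $\si/G=\ka+N/\ell$.

\begin{lemma}\label{lemma:sharp}
For each small $\eps>0$ there is a $c_\eps>0$ such that $\log\max f\le c_\eps\si/G$ implies
\begin{align}
\Ent(f)&\le2\left[(1+\rho)^2\trel+C\eps\si\right]\CD(f)+\ell^3,\label{eq:sharp}\\
\Ent(f)&\le C\si\CD(f)+C.\label{eq:tight}
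\end{align}
Here $C$ does not depend on $\eps$.
\end{lemma}

\section{The Mixing Time: Cutoff and Its Location}

\begin{thm}\label{thm:main}
Take any sequence of connected vertex-transitive graphs with $N\to\infty$, and let $\rho$ stay in a compact subset of $(0,\infty)$. Fix $\eps\in(0,1)$, and define $T_1,T_2$ by~\eqref{eq:T}.

\smallskip
(a) With no further assumptions, $(1-o(1))\max(T_1,T_2)\le\tmix(\eps)\le(1+o(1))(T_1+T_2)$.

\smallskip
(b) If the degrees are bounded, then $\tmix(\eps)=(1+o(1))(T_1+T_2)$.
\end{thm}

\begin{exm}
On the torus $\MZ_L^d$ we have $\trel\sim dL^2/(2\pi^2)$. Also, $\thit$ is of order $L^2$ for $d=1$, is asymptotic to $(2/\pi)L^2\log L$ for $d=2$, and is asymptotic to $G_dL^d$ for $d\ge3$. Here $G_d$ is the Green function of simple random walk on $\MZ^d$ at the origin. Hence there is cutoff at time
$$
\begin{cases}
\dfrac{(1+\rho)^2}{4\pi^2}\,L^2\log L,&d=1;\\[2ex]
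\Bigl(\dfrac{\rho(2+\rho)}\pi+\dfrac{(1+\rho)^2}{\pi^2}\Bigr)L^2\log L,&d=2;\\[2ex]
\Bigl(\rho+\dfrac{\rho^2}2\Bigr)G_dL^d,&d\ge3.
\end{cases}
$$
In dimension two, both mechanisms contribute to the leading constant.
\end{exm}

\begin{exm}
Part (a) gives cutoff, for any degrees, if $T_1/T_2$ tends to $0$ or to $\infty$. This covers all transitive expanders. On the hypercube, cutoff occurs at time $(\rho+\rho^2/2)N$.
\end{exm}

\begin{open}
Does (b) hold for unbounded degrees when $T_1$ and $T_2$ have the same order?
\end{open}

\section{Proofs}

\subsection{Proof of Lemma~\ref{lemma:product}}
Let $\CL^\circ$ be the generator of the open network. A state $\eta$ can be entered by a jump from $x$ to $y$ only if $g_y=1$, and the previous state then has weight $\nu_t(\eta)v_x/v_y$. Since $\sum_y(\Delta v)_y=0$,
$$
\frac{(\nu_t\CL^\circ)(\eta)}{\nu_t(\eta)}=\sum_{x,y}P(x,y)\Bigl(g_y\frac{v_x}{v_y}-g_x\Bigr)=\sum_{y\ne o}\frac{(\Delta v)_y}{v_y}(g_y-v_y).
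$$
Therefore $\partial_t\nu_t=\nu_t\CL^\circ-U_t\nu_t$. Apply the Feynman--Kac formula on a finite set of states, drop the nonnegative boundary term, and let the set increase. This gives
$\nu_t(E)\ge\ME[\exp(-\int_0^tU_s\,\md s);\,\eta(t)\in E]$, and (a) follows.

For (b), take a bounded increasing $F$. The basic coupling preserves order, so $F_s:=e^{(t-s)\CL^\circ}F$ is increasing. We have $\partial_s\nu_s(F_s)=-\nu_s(U_sF_s)$. Here $-U_s$ is a nonnegative combination of the variables $(1-v_x)\eta_x-g_x$, centered. For $j\ge1$, the covariance of this variable with $1(\eta_x\ge j)$ is $(j-1)(1-v_x)v_x^j\ge0$. Conditioning on the other coordinates, we get $\partial_s\nu_s(F_s)\ge0$. Thus $\ME F(\eta(t))\le\nu_t(F)$.

\subsection{Proof of Lemma~\ref{lemma:Phi}}
(a) Since $\CL\eta=\Delta g$, we have $\CL W=\ol g-g$. A jump from $x$ to $y$ changes $Q$ by $2(W_y-W_x)+2d(x,y)$. Using $g_x\eta_x=\eta_x$, we obtain
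$$
\CL Q=2\ip g{\rho-\eta}+2n\ol g=2(m+n)\ol g-2m.
$$
The terms with $\ol g$ cancel in $\CL\Phi_z$, which proves (a).

(b) We have $|Z(y,z)-Z(x,z)|\le d(x,y)$, and so $|W_y-W_x|\le m\,d(x,y)$. For the sum of squares, use $\CE(Z_z)=G$, $\CE(W)\le m^2G$, and $\sum_{x,y}P(x,y)d(x,y)^2\le2GN$.

(c) By Cauchy--Schwarz, $Q\ge W_z^2/G$. The function $w\mapsto\alpha w-w^2/(2nG)$ increases for $w\le mG$, and $W_z\le mG$. All these inequalities are equalities at $m\de_z$.

\subsection{Proof of Lemma~\ref{lemma:dissolve}}
Take a small $\de>0$. Let $\theta:=\de/\trel$, so that $\theta G\le\de$, and define
$$
e_z:=e^{\theta\Phi_z},\qquad\Lambda:=\sum_z\eta_ze_z.
$$

{\it Step 1.} By Lemma~\ref{lemma:Phi}, $\CL e_z\le-\theta(1-C\de)e_z$ if $z$ is occupied. If $z$ is empty, then $(\Delta\Phi)_z=\alpha\rho>0$, and so $(\Delta e)_z\ge0$ by convexity. Consequently, $\ip e{\CL\eta}=-\ip{\Delta e}{1-g}\le0$. Simultaneous jumps of $\eta_z$ and $e_z$ contribute at most $C\theta\sum_{x,y}P(x,y)d(x,y)(e_x+e_y)$ to $\CL\Lambda$. Altogether,
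\begin{equation}\label{eq:lyap}
\CL\Lambda\le-\theta(1-C\de)\Lambda+C\theta\sum_ze_z.
\end{equation}

{\it Step 2.} From $\eta=\rho-\Delta W$ and $(e^a-e^b)(a-b)\ge4(e^{a/2}-e^{b/2})^2$, we get
$\Lambda\ge\CE(W,e)\ge4\CE(\sqrt e)/(\alpha\theta)$. The Poincar\'e inequality of the walk gives
$$
\sum_ze_z\le C\de\Lambda+N^{-1}\Bigl(\sum_z\sqrt{e_z}\Bigr)^2.
$$
Let $\tau:=\rho\trel(1+\log R)$. Then $W\ge-\tau$ and $\ol W=0$, so at most $N/8$ vertices have $W_z>7\tau$. Use Cauchy--Schwarz on these vertices and $\Phi\le\alpha W$ on the others. The last term above is then at most $\frac14\sum e_z+2Ne^{7\alpha\theta\tau}$. For small $\de$, we conclude that $\sum e_z\le C\de\Lambda+CNR$. By~\eqref{eq:lyap},
$$
\ME\Lambda(t)\le m\exp\bigl(\theta T_*-\theta(1-C\de)t\bigr)+CNR.
$$
Choose $\de$ small in terms of $\eps$. For $t\ge(1+\eps)T_1$, we get $\MP(\Lambda(t)>NR\ell^4)\le C\ell^{-4}$.

{\it Step 3.} Suppose $\Lambda\le NR\ell^4$. Jensen's inequality with weights $\eta_z/m$ gives $\Lambda/m\ge e^{\theta Q/(2n)}$. Therefore $\sum\eta_ze^{\theta\alpha W_z}\le\Lambda^2/m$. For $a:=\theta^{-1}\log(R^3\ell^8)$, the set $\{W>a\}$ thus carries at most $C\ka$ particles. The function $u:=(W-a)^+$ vanishes somewhere, so
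$$
(\max u)^2\le4G\CE(u)\le4G\CE(u,W)\le4G\ip u\eta\le CG\ka\max u.
$$
Hence $-\tau\le W\le a+C\trel$, as required.

\subsection{Proof of Lemma~\ref{lemma:crude}}
For $\xi\in\Omega_{m-1}$, let $H_\xi(x):=\sqrt{f(\xi+\de_x)}$. Write $\int\cdot\,\md\xi$ for $|\Omega_m|^{-1}\sum_{\xi\in\Omega_{m-1}}$. Then $\CD(f)=\int\CE(H_\xi)\,\md\xi$. For $V'\subseteq V$, define
$$
\CV_{V'}(f):=\int\min_{a\in\mathbb R}\sum_{x\in V'}(\xi_x+1)(H_\xi(x)-a)^2\,\md\xi.
$$
We bound the entropy by $\CV_V$, and then $\CV_V$ by $\CD$. The first bound does not involve the graph.

\begin{lemma}\label{lemma:urn}
We have $\Ent(f)\le C\CV_V(f)+C$, uniformly for $\rho$ in compact subsets of $(0,\infty)$.
\end{lemma}

\begin{proof}
For a probability measure $q$, let $\Ent_q(F):=q(F\log F)-q(F)\log q(F)$. Rothaus' lemma \cite[Lemma 5.1.4]{BGL} states that $\Ent_q((u+a)^2)\le\Ent_q(u^2)+2q(u^2)$ for all constants $a$. Since $q_iu_i^2\le q(u^2)$, it implies
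\begin{equation}\label{eq:rothaus}
\Ent_q(u^2)\le\sum_iq_i\bigl(2+\log(1/q_i)\bigr)(u_i-a)^2.
\end{equation}
Let $q$ be geometric with parameter $\phi$, and take $a=u_0$. Insert the Cauchy--Schwarz bound $(u_i-u_0)^2\le C\sum_{j<i}\phi^{(j-i)/2}(u_{j+1}-u_j)^2$, and sum over $i$. After tensorization, this gives
\begin{equation}\label{eq:grand}
\Ent_\nu(F)\le C\sum_x\nu\Bigl[(\eta_x+1)\bigl(\sqrt{F(\eta+\de_x)}-\sqrt{F(\eta)}\bigr)^2\Bigr].
\end{equation}

To apply~\eqref{eq:grand}, we extend $f$ to other particle numbers. For $\xi\in\Omega_{j-1}$, let $q_\xi(x):=(\xi_x+1)/(j+n)$. If $\xi$ is uniform and $x\sim q_\xi$, then $\xi+\de_x$ is uniform on $\Omega_j$. Hence
$$
f_m:=f,\qquad f_{j-1}(\xi):=\sum_xq_\xi(x)f_j(\xi+\de_x)
$$
defines probability densities with respect to the uniform laws. Let $\nabla_j(\xi;x,y):=(\sqrt{f_j(\xi+\de_x)}-\sqrt{f_j(\xi+\de_y)})^2$. Let $E_j$ be its mean, for uniform $\xi\in\Omega_{j-1}$ and independent $x,y\sim q_\xi$. Note that $E_m=2\CV_V(f)/m$.

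The function $(\sqrt a-\sqrt b)^2$ is jointly convex. Joining $\zeta+2\de_x$ to $\zeta+2\de_y$ through $\zeta+\de_x+\de_y$, we get
$$
(j+n)\nabla_{j-1}(\zeta;x,y)\le\sum_z(\zeta_z+1)\nabla_j(\zeta+\de_z;x,y)+2\nabla_j(\zeta+\de_x;x,y)+2\nabla_j(\zeta+\de_y;x,y).
$$
Multiply by $(\zeta_x+1)(\zeta_y+1)$ and sum over $\zeta$. The coefficient of $\nabla_j(\xi;x,y)$ on the right is at most $(j+3)(\xi_x+1)(\xi_y+1)$. Since $|\Omega_{j-1}|/|\Omega_{j-2}|=(j+n-1)/(j-1)$,
$$
E_{j-1}\le\frac{(j+3)(j+n)}{(j-1)(j+n-1)}\,E_j.
$$
Let $w:=\lfloor\sqrt N\rfloor$ and $m-2w\le j\le m$. Then $E_j\le CE_m$. By the chain rule for entropy and~\eqref{eq:rothaus} with $q=q_\xi$, we have $\Ent(f_j)-\Ent(f_{j-1})\le C\ell E_j$. Therefore $\Ent(f_j)\ge\Ent(f)-CNE_m$.

Put $a_j:=(1-|j-m+w|/w)^+$, and $F:=a_j^2f_j$ on $\Omega_j$, with $F=0$ if $a_j=0$. By Stirling's formula, $\nu(\Omega_j)\ge cN^{-1/2}$ in our range of $j$. Thus
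$$
\Ent_\nu(F)\ge\sum_j\nu(\Omega_j)a_j^2\Ent(f_j)\ge c\Ent(f)-CNE_m.
$$
By convexity again, the right side of~\eqref{eq:grand} is at most $CN\max_j[(a_j-a_{j-1})^2+E_j]\le C+CNE_m$.
\end{proof}

\begin{lemma}\label{lemma:weighted}
Take $t>0$ and $\xi\in\Omega_{m-1}$. Let $K:=(I-t\Delta)^{-1}$, $w:=\xi+1$, and $\beta:=1+\rho+t^{-1}\osc Z\xi$. Then for every function $H$ on $V$,
$$
\sum_xw_x(H_x-\ol H)^2\le\beta(\trel+t)\CE(H),\qquad\sum_{x,z}w_xK(x,z)(H_x-H_z)^2\le3\beta t\,\CE(H).
$$
\end{lemma}

\begin{proof}
The matrix $K$ is stochastic and positive definite, and $K\xi=\ol\xi+t^{-1}(I-K)Z\xi$. Hence $Kw\le\beta$. The nonnegative matrix $K\operatorname{diag}(w)$ has row sums, and so spectral radius, at most $\beta$. Equivalently,
\begin{equation}\label{eq:hardy}
\ip w{u^2}\le\beta\ip u{K^{-1}u}=\beta\left(\|u\|^2+t\CE(u)\right)\quad\mbox{for all }u.
\end{equation}
Taking $u=H-\ol H$, we get the first inequality. Now let $u:=KH$, so that $H=u-t\Delta u$. Expanding $K^{-1}(u^2)$, we find
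$$
\sum_zK(x,z)(H_x-H_z)^2=(H_x-u_x)^2+(K\Gamma)_x,\qquad\Gamma_x:=(H_x-u_x)^2+t\sum_yP(x,y)(u_y-u_x)^2.
$$
By~\eqref{eq:hardy} and the spectral theorem, $\ip w{(H-u)^2}\le\beta t\CE(H)$. Also, $\ip{Kw}\Gamma\le\beta\sum_x\Gamma_x\le2\beta t\CE(H)$.
\end{proof}

If $\osc Z\xi>a+2G$, then every $\xi+\de_x$ has $\osc W>a$. Therefore
\begin{equation}\label{eq:discard}
\int1(\osc Z\xi>a+2G)\sum_x(\xi_x+1)H_\xi(x)^2\,\md\xi\le m\,\mu(\osc W>a).
\end{equation}
For all other $\xi$, apply Lemma~\ref{lemma:weighted} with $t=a+2G$. Together with Lemma~\ref{lemma:urn}, this proves Lemma~\ref{lemma:crude}.

\subsection{Proof of Lemma~\ref{lemma:sharp}}
We split $V$ into blocks, and bound separately the entropy inside the blocks and the entropy of their particle numbers.

\subsubsection{A random partition}
Let $t:=\eps\si$ and $K:=(I-t\Delta)^{-1}$. By transitivity, $NK(x,z)\le NK(x,x)\le b:=1+\thit/t$. Let $M:=\lceil b\log(1/\eps)\rceil\le C_\eps\thit/\si\le C_\eps\ell$. Take independent uniform vertices $z_1,\ldots,z_M$. Given these, each $x$ {\it accepts} $z_i$ independently with probability $NK(x,z_i)/b$.

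Put a uniform random set of $\lceil\eps N\rceil$ vertices into $V_0$. Each remaining $x$ joins $V_i$, where $i$ is the first index it accepts, and joins $V_0$ if there is none. Finally, merge into $V_0$ all blocks with fewer than $\eps N/M$ vertices. Every resulting block has size $L_i\ge\eps N/M$. Also $\ME|V_0|\le4\eps N$, and the construction is invariant under automorphisms. Thus
\begin{equation}\label{eq:partition}
\MP(x\in V_0)\le4\eps,\qquad\MP(x\in V_i\mbox{ and }z_i=z\mbox{ for some }i\ge1)\le K(x,z).
\end{equation}

Given the partition, let $k_i$ be the number of particles in $V_i$. Call $\eta$ {\it bad} if $\osc W>\eps^2\si/2$, or if $|k_i/L_i-\rho|>\eps$ for some $i$. Since $\|Z_x\|^2\le\si G$ and $|Z|\le G$, Lemma~\ref{lemma:conc} (a) gives $\pi(\mathrm{bad})\le\exp(-2c_\eps\si/G)$ for a suitable $c_\eps$. Under our assumption on $f$, we get $\mu(\mathrm{bad})\le\exp(-c_\eps N/\ell)$. Now~\eqref{eq:tight} follows from Lemma~\ref{lemma:crude}. Below, bad configurations contribute at most $N^C\mu(\mathrm{bad})=o(1)$ to each estimate.

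By~\eqref{eq:discard}, we may restrict to $\osc Z\xi\le\eps t$. Lemma~\ref{lemma:weighted} gives
\begin{equation}\label{eq:V}
\CV_V(f)\le(1+\rho+\eps)(\trel+\eps\si)\CD(f)+o(1),\qquad\ME\sum_i\CV_{V_i}(f)\le C\eps\si\CD(f)+o(1).
\end{equation}
In the second bound, $\ME$ averages over partitions. We used~\eqref{eq:partition}, with $a=\ol{H_\xi}$ on $V_0$ and $a=H_\xi(z_i)$ on $V_i$.

\subsubsection{Entropy inside the blocks}
Given $(k_i)$, the measure $\pi$ is a product of uniform measures on the blocks. Tensorize, and apply Lemma~\ref{lemma:urn} in each block with $|k_i/L_i-\rho|\le\eps$. In the other blocks, bound relative entropy by $\log|\Omega_m|\le CN$. The mean conditional relative entropy of $\mu$ given $(k_i)$ is then at most
\begin{equation}\label{eq:micro}
C\sum_i\CV_{V_i}(f)+CM.
\end{equation}

\subsubsection{Entropy of the particle numbers}
Let $a_x:=k_i/L_i-\rho$ for $x\in V_i$, and $S:=\sum_xa_x^2$. The rate function of the geometric law has second derivative $1/(\rho(1+\rho))$ at its mean. By Stirling's formula, the relative entropy of $(k_i)$ is at most
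\begin{equation}\label{eq:macro}
\mu\bigl[-\log\pi(k_0,k_1,\ldots)\bigr]\le\frac{1+C\eps}{2\rho(1+\rho)}\,\mu(S)+CM\ell.
\end{equation}
Take a uniform $\xi\in\Omega_{m-1}$ and independent $x,y\sim q_\xi$. The pair $\eta=\xi+\de_x$, $\eta'=\xi+\de_y$ is exchangeable with marginals $\pi$. Given $\eta$, the vertex $x$ has law $\eta/m$. Moreover, $S(\eta')-S(\eta)=2(a_y-a_x)+O(M/(\eps N))$, where $a=a(\eta)$. We have $\ME[a_x\mid\eta]=S/m$ and $\ME[a_y\mid\eta,x]=(S-a_x)/(m+n)$. If $\eta$ is not bad, then both $a_x^2$ and $a_y^2$ have conditional mean at most $(1+C\eps)S/N$. Writing $S'=S(\eta')$, we obtain
$$
N\ME[S-S'\mid\eta]\ge\frac{2S}{\rho(1+\rho)}-C_\eps M,\qquad N\ME[(S-S')^2\mid\eta]\le(8+C\eps)S+1,
$$
the latter for $\eta$ not bad. By exchangeability and Cauchy--Schwarz,
$$
\ME[(S-S')f(\eta)]=\ME\Bigl[(S-S')\sqrt{f(\eta)}\bigl(\sqrt{f(\eta)}-\sqrt{f(\eta')}\bigr)\Bigr]\le\Bigl(\frac{2\CV_V(f)}m\,\ME[(S-S')^2f(\eta)]\Bigr)^{1/2}.
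$$
Solving for $\mu(S)$ gives $\mu(S)\le(4+C\eps)\rho(1+\rho)^2\CV_V(f)+C_\eps M$. Insert this into~\eqref{eq:macro}, add~\eqref{eq:micro}, and average over partitions using~\eqref{eq:V}. The result is~\eqref{eq:sharp}.

\subsection{Proof of Theorem~\ref{thm:main}: the upper bound}
Let $f_t$ be the density at time $t$. Recall that $\partial_t\Ent(f_t)\le-4\CD(f_t)$ and that $\max f_t$ does not increase. Also,
\begin{equation}\label{eq:trunc}
\mu(\log f>u)\le(\Ent(f)+1)/u.
\end{equation}
Fix a small $\eps>0$, and wait for time $(1+\eps)T_1$. The entropy is at most $\log|\Omega_m|\le CN$. By Lemmata~\ref{lemma:dissolve} and~\ref{lemma:crude}, it falls to $C_\eps N\ell^{-4}$ within a further time $C_\eps\trel\log(R\ell)\log\ell$. This time is $o(T_1+T_2)$, because $T_1+T_2$ is of order $\trel(R+\ell)$.

Now condition on $\{\log f\le N\ell^{-2}\}$. By~\eqref{eq:trunc}, this changes the law by $o(1)$ in total variation. Lemma~\ref{lemma:sharp} applies to the conditioned process at all later times. By~\eqref{eq:sharp}, the entropy is at most $2\ell^3$ after a further time $T_2+C\eps\si\ell$. By~\eqref{eq:tight}, it is bounded after a further time $C\si\log\ell$.

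Condition once more, on $\{f\le\ell\}$, again at cost $o(1)$. Morris' theorem \cite{Morris} says that on the complete graph the process has relaxation time at most $C(1+\rho)^2$. Hence, for every $F$,
$$
\Var_\pi F\le C\int\min_a\|F(\xi+\de_\cdot)-a\|^2\,\md\xi\le-C\trel\,\pi(F\CL F).
$$
After a further time $\trel\sqrt\ell$, the density is therefore $1+o(1)$ in $L^2(\pi)$. The total time is at most $(1+C\eps+o(1))(T_1+T_2)$, uniformly in the initial configuration.

\subsection{Proof of Theorem~\ref{thm:main}: the lower bounds}

\subsubsection{Overview of the proof}
First, start from $m\de_o$. By Lemma~\ref{lemma:Phi}, $\Phi_o(t)\ge T_*-t$, up to a martingale with variance at most $CGt$. At $t=(1-\de)T_*$, this gives $\alpha W_o\ge\Phi_o\ge\de T_*/2$ w.h.p. Under $\pi$ this event has probability $o(1)$, by Lemma~\ref{lemma:conc} (a). This proves the lower bound $T_1$.

Passing to subsequences, we may assume from now on that $R=O(\ell)$. Let $\la:=\ga/(1+\rho)^2$, so that $T_2=\ell/(2\la)$. We shall construct a function $Y$ on $\Omega_m$ with the following three properties.

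\begin{lemma}\label{lemma:persist}
There are $\eps_0,C>0$ with the following property. Fix $a>0$, $\de\in(0,1)$ and $\eps\in(0,\eps_0]$. If $\eta(0)$ has law $\mu\le e^{\eps\ka}\pi$, then at time $(1-\de)T_2$ the total variation distance to $\pi$ is at least $\mu(Y\ge a\ka)-C\eps/a-o(1)$.
\end{lemma}

\begin{lemma}\label{lemma:tilt}
For small $\eps>0$, there is a law $\mu\le e^{C\eps^2\ka}\pi$ with $\mu(Y\ge\eps\ka/4)\ge1-C\eps$.
\end{lemma}

\begin{lemma}\label{lemma:wave}
Suppose the degrees are bounded and $R\ge c\ell$. For small $\de,\eps>0$, there are an initial law, a time $t_0\ge(1-\de)T_1$, and an event of probability $1-o(1)$, determined by time $t_0$, with the following property. Given this event, $Y(t_0)\ge c\ka$, and the law of $\eta(t_0)$ is at most $e^{C\eps\ka}\pi$. The constants do not depend on $\eps$.
\end{lemma}

By convexity of total variation, random initial conditions are allowed in a lower bound. Letting $\eps\to0$, Lemmata~\ref{lemma:persist} and~\ref{lemma:tilt} give the lower bound $T_2$. This proves (a), and also (b) when $R/\ell\to0$. In the remaining case, Lemmata~\ref{lemma:persist} and~\ref{lemma:wave} and the Markov property give (b).

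\subsubsection{An approximate eigenfunction}
Let $\Pi$ be the projection onto the eigenspace of $\ga$, and let $\psi_x:=\Pi(x,o)/\Pi(o,o)$. The multiplicity of $\ga$ is at most $R$, so $\|\psi\|^2\ge\ka$. The vectors $\mathbf u_x:=\Pi\de_x/\sqrt{\Pi(o,o)}$ have unit length, $\psi_x=\ip{\mathbf u_x}{\mathbf u_o}$, and $\sum_yP(x,y)\|\mathbf u_y-\mathbf u_x\|^2=2\ga$. Therefore
\begin{equation}\label{eq:psi}
|\psi|\le\psi_o=1,\qquad\sum_yP(x,y)(\psi_y-\psi_x)^2\le2\ga,\qquad\CE(\psi u)\le4\CE(u)\ \mbox{ if }\ \ol u=0.
\end{equation}
Let $\tilde g:=g-\phi$, and define
$$
X:=\ip\psi\eta,\quad Q_\psi:=\CE(\psi W,W),\quad Y:=X+\frac{\ga Q_\psi}{2(1+\rho)},\quad A\eta:=\Delta(\psi W)-\psi\Delta W.
$$
We have $(A\eta)_x=\sum_yP(x,y)(\psi_y-\psi_x)(W_y-W_x)-\ga\psi_xW_x$. So~\eqref{eq:psi} gives $\|A\eta\|^2\le9\ga Q(\eta)$ and $|Q_\psi|\le2Q$. The vector $b:=A\de_o+1/N$ has $\|b\|^2\le16/\ka$. For a configuration with any number of particles, put
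$$
D:=\ga Q+|\ip{A\eta}{\tilde g}|+|(\ol g-\phi)X|+\ka\ip b{\tilde g}^2+\sqrt{NR}.
$$

\begin{lemma}\label{lemma:Y}
(a) On $\Omega_m$ we have $\CL Y+\la Y\ge-C\ga D$. If $R\ge2$ and $\eta=\zeta+k\de_o$, with $k\ge0$ and $\zeta_o=1$, then also
$$
(\CL Y+\la Y)(\eta)\ge c\ga k^2/\ka-C\ga D(\zeta).
$$

(b) The predictable quadratic variation of $Y$ grows at rate at most $C\ga NR$.

(c) For $p\ge\sqrt{NR}$, we have $\|D\|_{L^p(\nu)}\le Cp(1+p/\ka)$. The same holds for $\pi$ and for $\nu(\cdot\mid\eta_o=1)$.
\end{lemma}

\begin{proof}
(a) Let $\tilde\eta:=\eta-\rho$, so that $Q_\psi=\ip{\psi\tilde\eta}W$ on $\Omega_m$. Then
$$
\CL Q_\psi=\ip{\psi\tilde\eta}{\ol g-g}+\ip{\Delta(\psi W)}{\tilde g}+\sum_{x,y}g_xP(x,y)(\psi_x+\psi_y)d(x,y).
$$
The first two terms add up to $-2\ip\psi{\tilde\eta\tilde g}+(\ol g-\phi)X+\ip{A\eta}{\tilde g}$. By~\eqref{eq:psi} and Cauchy--Schwarz, the third is $2\ip\psi g+O(\sqrt{NR})$. Since $\eta_xg_x=\eta_x$, we have $\ip\psi{\tilde\eta\tilde g}=X/(1+\rho)-\rho\ip\psi g$. Finally, $\CL X=-\ga\ip\psi g$. The terms with $\ip\psi g$ cancel in $\CL Y$, and
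$$
\CL Y+\la Y=\frac\ga{2(1+\rho)}\Bigl[\la Q_\psi+(\ol g-\phi)X+\ip{A\eta}{\tilde g}+O(\sqrt{NR})\Bigr].
$$
This gives the first claim. For the second, $\eta$ and $\zeta$ have the same $g$, and $Q_\psi(\de_o)=G(1-1/R)\ge G/2$. By~\eqref{eq:psi}, $\ga Q_\psi(\eta)\ge k^2/(4\ka)-C\ga Q(\zeta)$. The next two terms differ from their values at $\zeta$ by $k\ip b{\tilde g}$. Young's inequality absorbs this into a small multiple of $k^2/\ka$ and a multiple of $D(\zeta)$.

(b) A jump from $x$ to $y$ changes $Q_\psi$ by $u_y-u_x+(\psi_x+\psi_y)d(x,y)$, where $u:=\psi W+Z(\psi\tilde\eta)$. By~\eqref{eq:psi} and duality, $\CE(u)\le16Q$. The rate is thus at most $C(\ga N+\ga^2m^2G)\le C\ga NR$.

(c) Lemma~\ref{lemma:conc} (b) gives $\|\ga Q\|_{L^p}\le C(R+p+p^2/\ka)$. The third and fourth terms of $D$ are products of linear statistics, which are bounded by Lemma~\ref{lemma:conc} (a). It remains to treat $\ip{A\eta}{\tilde g}=\sum_{x,y}A(x,y)\tilde g_x\tilde\eta_y$. As $|A(x,x)|\le3\ka^{-1/2}$, the diagonal part has norm at most $C\ka^{-1/2}(N+p)\le Cp$. The off-diagonal part is four times the average of $\sum_{x\in I,\,y\notin I}$ over all subsets $I\subseteq V$. For fixed $I$, condition on $\eta$ outside $I$ and apply Hoeffding's and Jensen's inequalities. The norm of this sum is at most
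$$
C\sqrt p\,\bigl\|\,\|A(\tilde\eta1_{V\setminus I})\|\,\bigr\|_{L^p}\le C\sqrt p\,\bigl\|\,\|A\tilde\eta\|\,\bigr\|_{L^p}\le C\sqrt p\,\|\ga Q\|_{L^p}^{1/2}.
$$
This proves the bound for $\nu$. The other two measures are at most $C\sqrt N\nu$.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lemma:persist}}
We have $\si\le C\trel$ and $\ka\le\si/G$. If $\eps_0$ is small, then~\eqref{eq:sharp} applies at all times with its bracket at most $4/(3\la)$. Hence
$$
\Ent(f_t)\le\eps\ka e^{-3\la t/2}+\ell^3.
$$
By Lemma~\ref{lemma:Y} (c), $\pi(D>C's)\le e^{-s}$ for $\sqrt{NR}\le s\le\ka$. Apply the entropy inequality $\pi(fF)\le\Ent(f)+\log\pi(e^F)$ to $F=\frac12\min(D/C',\ka)$. Since $\MP(D(t)>C'\ka)\le e^{(\eps-1)\ka}$ and $D\le N^C$, we obtain
$$
\ME D(t)\le C\eps\ka e^{-3\la t/2}+C\sqrt{NR}.
$$
By Lemma~\ref{lemma:Y} (a), (b) and Dynkin's formula,
$$
\ME\bigl(Y(0)-e^{\la t}Y(t)\bigr)^+\le C\eps\ka+Ce^{\la t}\sqrt{NR}.
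$$
At $t=(1-\de)T_2$ we have $e^{\la t}=N^{(1-\de)/2}$, and the last term is $o(\ka)$. Thus $Y(t)\ge a\ka e^{-\la t}/2=N^{(1+\de)/2-o(1)}$ with probability at least $\mu(Y\ge a\ka)-C\eps/a-o(1)$. On the other hand, $|Y|\le|X|+D\le N^{1/2+o(1)}$ w.h.p. under $\pi$.

\subsubsection{Proof of Lemma~\ref{lemma:tilt}}
Let $\nu'$ be the product of geometric laws with means $\rho+\eps\ka\psi_x/\|\psi\|^2$. These lie within $\eps$ of $\rho$ and add up to $m$. By the local limit theorem, $\nu'(\Omega_m)\ge cN^{-1/2}$. Under $\nu'$, the mean of $X$ is $\eps\ka$, and the mean of $\log(\md\nu'/\md\nu)$ is at most $C\eps^2\ka$. Both are within $N^{2/3}$ of their means, except with probability $Ce^{-cN^{1/3}}$. It follows that $\pi(X\ge\eps\ka/2)\ge e^{-C\eps^2\ka}$.

Let $\mu$ be $\pi$ conditioned on this event. H\"older's inequality and Lemma~\ref{lemma:Y} (c), with $p=C\eps^2\ka$, give $\mu(D)\le C\eps^2\ka$. Since $Y\ge X-D$, Markov's inequality finishes the proof.

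\subsubsection{Proof of Lemma~\ref{lemma:wave}}
Take $h$ from Example~\ref{exm:h}, and let $\CN:=\{x\ne o:\,h_x<1/2\}$. By Lemma~\ref{lemma:green}, $1/(2G)\le h\le1+o(1)$ outside $o$. By Lemma~\ref{lemma:geometry}, $G\le C\ell$, and we can choose $B=o(\ka)$ with
$$
B\ge N^{3/4},\qquad\|h-1\|^2\le B,\qquad\sum_{x\in\CN}h_x^{-1}\le B.
$$
Fix $r_0>1$ close to $1$, and let
$$
r=r(t):=\sqrt{r_0^2+2t/\thit},\qquad v:=1-h/r.
$$
Define $t_0$ by $N(1+\rho-r(t_0))=\eps\ka$. Then $t_0\ge(1-\de)T_1$ if $r_0$ is close enough to $1$. Constants below may depend on $r_0$.

Start the open network from $\nu_0$, and put $\eta_o:=m-\sum_{x\ne o}\eta_x$. W.h.p., $\eta_o(0)\ge2$. Until $\eta_o$ vanishes, this is the zero-range process on $\Omega_m$. On the exceptional initial event, start the latter arbitrarily.

To pass from fixed times to all times, we use the following {\it holding argument}. After any stopping time, the configuration stays frozen for a time $N^{-2}$ with probability at least $1/2$. So the probability of visiting a set before $t_0$ is at most $2N^2$ times the mean time spent in it before $t_0+1$. Note that $t_0\le CN\ell$.

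\smallskip
{\it Step 1: few particles are near the pile.} By Lemma~\ref{lemma:product} (b), with $r_0+t/\thit$ in place of $r$, the open network is dominated by independent geometric variables with means at most $C/h_x\le CG$. Chernoff's bound gives $\MP(\sum_{\CN}\eta_x(t)>CB)\le e^{-B/G}$. By the holding argument, w.h.p.
\begin{equation}\label{eq:near}
\sum_{x\in\CN}\eta_x(t)\le CB\quad\mbox{for all }t\le t_0.
\end{equation}

{\it Step 2: static estimates.} For our choice of $v$,
$$
U_t=\frac1{r\thit}\sum_{x\ne o}\frac{\chi_x}{v_x},\qquad\chi_x:=g_x-v_x-\frac{h_x(\eta_x+1)-r}{r^2}.
$$
Under $\nu_t$, the $\chi_x$ are independent and centered, with uniformly exponential tails. Write $U=U'+U''$, where $U'$ is obtained by replacing each denominator $v_x$ by $1-1/r$. The coefficients of $\chi_x$ in $\thit U''$ are $O(|h_x-1|)$. Let $\zeta$ be $\eta$ with its value at $o$ replaced by $1$, and let $\nu^\circ$ be the marginal of $\nu$ outside $o$.

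Take $B\le s\le\ka$. Outside a set of $\nu_t$-measure $Ce^{-2s}$, every configuration satisfying the bound in~\eqref{eq:near} has
\begin{equation}\label{eq:static}
\thit|U''_t|\le C_1s,\qquad\ga Q(\zeta)\le Cs,\qquad\log\frac{\nu_t(\eta)}{\nu^\circ(\eta)}\le Cs+CN(1+\rho-r)^2.
\end{equation}
The first bound is Lemma~\ref{lemma:conc} (a). For the second, use that $\sqrt Q$ is a seminorm. The part of $\zeta$ on $\CN\cup\{o\}$ has energy at most $CGB^2\le C\trel B$. The mean of the remaining part is within $C\sqrt B$ of the constant $r-1$ in norm, so it has energy at most $C\trel B$. Its fluctuation is bounded by Lemma~\ref{lemma:conc} (b). In the third bound, $\CN$ contributes at most $CB$. Elsewhere, $v_x$ stays away from $0$ and $1$. There Lemma~\ref{lemma:conc} (a) bounds the contribution by $Cs+C\sum(v_x-\phi)^2$, and $\sum(v_x-\phi)^2\le CB+CN(1+\rho-r)^2$.

\smallskip
{\it Step 3: the product law tracks the process.} Let $B(t):=B\exp(4C_1t/\thit)\le CB$. Let $\vartheta$ be the first time at which $\int_0^tU\,\md s\ge B(t)$, or $\eta_o\le1$, or $t=t_0$. Apply Lemma~\ref{lemma:product} (a), with $b=B(t)+1$, to the exceptional set of~\eqref{eq:static} with $s=B(t)$. The resulting probability is at most $Ce^{-B}$. For a frozen $\eta\in\Omega_m$, the integral of $U$ and both sides of~\eqref{eq:static} change by $o(1)$ in time $N^{-2}$. By the holding argument, w.h.p.~\eqref{eq:static} holds for all $t\le\vartheta$, with $s=B(t)$ and doubled constants.

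To control $U'$, put
$$
\Upsilon:=N^{-1}\ip h{\eta+1}=1+\rho-W_o/\thit\ge1.
$$
Since $Q(\eta)-W_o^2/G=\min_aQ(\eta-a\de_o)\in[0,Q(\zeta)]$, the definition of $\Phi_o$ gives
$$
\frac{\Phi_o}{\thit}=\frac{(1+\rho)^2-\Upsilon^2}2+O\Bigl(\frac B{NR}\Bigr),\qquad t\le\vartheta.
$$
Up to $\vartheta$, the drift of $\Phi_o$ is $-1$. By Lemma~\ref{lemma:Phi} (b) and Doob's inequality, w.h.p. the martingale parts of $\Phi_o/\thit$ and $\Upsilon$ stay below $N^{-1/3}$ in absolute value. Also $|\Upsilon(0)-r_0|\le N^{-1/3}$ w.h.p. As $R\to\infty$, we conclude that
\begin{equation}\label{eq:track}
\sup_{t\le\vartheta}N|\Upsilon(t)-r(t)|\le CB/R+CN^{2/3}=o(B).
\end{equation}
Before $\vartheta$ we have $\thit\CL\Upsilon=1-\ol g$. Summing the $\chi_x$, we get
$$
U'_t=-\frac N{r-1}\Bigl[\CL\Upsilon-\dot r+\frac{\Upsilon-r}{r^2\thit}\Bigr]+O(1/\thit).
$$
Integration by parts, \eqref{eq:track} and the martingale bound give $\int_0^tU'\,\md s=o(B)$ for $t\le\vartheta$. Also $\int_0^tU''\,\md s\le B(t)/2$. Therefore the integral of $U$ does not reach $B(t)$ at time $\vartheta$.

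Next, $W_o=G(\eta_o-1)+\ip{Z_o}\zeta$, and $|\ip{Z_o}\zeta|\le\sqrt{GQ(\zeta)}=o(G\ka)$. By~\eqref{eq:track},
\begin{equation}\label{eq:pile}
\eta_o(t)=N(1+\rho-r(t))+o(\ka)\ge\eps\ka/2,\qquad t\le\vartheta.
\end{equation}
Hence $\vartheta=t_0$ on the intersection $\CA$ of all the above events, and $\MP(\CA)\to1$. By Lemma~\ref{lemma:product} (a) and the third bound in~\eqref{eq:static}, for every set $E$ of configurations outside $o$,
\begin{equation}\label{eq:density}
\MP(\CA,\ \eta(t)\in E)\le e^{p(t)}\nu^\circ(E),\qquad p(t):=CB+CN(1+\rho-r(t))^2,\quad t\le t_0.
\end{equation}
We have $p(t_0)=o(\ka)$, and $\eta_o(t_0)\le2\eps\ka$ on $\CA$. On $\Omega_m$, we have $\nu^\circ(\eta)\le C\phi^{-\eta_o}\pi(\eta)$. This proves the required bound on the law of $\eta(t_0)$.

\smallskip
{\it Step 4: the pile leaves a wave.} Write $t=t_0-s\trel$. Since $r\le1+\rho$, the estimate~\eqref{eq:pile} gives $\eta_o(t)-1\ge s\ka/(1+\rho)$ on $\CA$. Also, $p(t)\le o(\ka)(1+s)^2$, uniformly in $s$. By~\eqref{eq:density}, H\"older's inequality and Lemma~\ref{lemma:Y} (c), we have $\ME[D(\zeta(t));\CA]\le o(\ka)(1+s)^4$. On $\CA$, Lemma~\ref{lemma:Y} (a) gives
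$$
Y(t_0)\ge e^{-\la t_0}Y(0)+\int_0^{\ga t_0}e^{-s/(1+\rho)^2}\bigl[c\ka s^2-CD(\zeta(t_0-s\trel))\bigr]\md s+\mathcal M,
$$
where $\ME\mathcal M^2\le CNR$ by Lemma~\ref{lemma:Y} (b). The first term is $O(NRe^{-cR})=o(\ka)$. The terms with $D$ and $\mathcal M$ are $o(\ka)$ in probability. Thus $Y(t_0)\ge c\ka$ w.h.p. Lemma~\ref{lemma:wave} is proved, and with it Theorem~\ref{thm:main}.

\section{Appendix}

\begin{lemma}\label{lemma:green}
For all $x,y,z\in V$ and all functions $u$ on $V$:

(a) $|Z(x,y)|\le G\le\trel$, $\ \|Z_x\|^2\le\trel G$, and $(\osc u)^2\le4G\CE(u)$;

(b) $1/2\le d(x,y)\le2G$ if $x\ne y$, $\ \sum_yP(x,y)d(x,y)=n/N$, and $|Z(y,z)-Z(x,z)|\le d(x,y)$;

(c) $NZ(x,y)\ge-\trel(1+\log R)$.
\end{lemma}

\begin{proof}
The matrix $Z$ is positive semidefinite with constant diagonal, and its nonzero eigenvalues lie in $[1/2,\trel]$. Moreover, $2d(x,y)=Q(\de_x-\de_y)$, $(u_x-u_y)^2\le2d(x,y)\CE(u)$, and $-\Delta Z_x=\de_x-1/N$. This gives (a) and the first two claims of (b). The third is the triangle inequality for $Nd(x,y)$, which is the mean hitting time of $y$ from $x$. For (c), write $Z=\int_0^s(e^{t\Delta}-1/N)\,\md t+e^{s\Delta}Z$. The entries of the last matrix are at most $e^{-\ga s}G$ in absolute value. Take $s=\trel\log R$.
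\end{proof}

\begin{lemma}\label{lemma:conc}
Let $p\ge1$.

(a) If $\chi_x$ are independent and centered, with uniformly exponential tails, then for every vector $b$,
$$
\|\ip b\chi\|_{L^p}\le C\bigl(\sqrt p\,\|b\|+p\max|b|\bigr).
$$
For uniformly bounded $\chi_x$, the second term can be omitted.

(b) If $\eta_x$ are independent geometric variables with uniformly bounded means (possibly zero), then
$$
\|Q(\eta-\ME\eta)\|_{L^p}\le C\bigl(\thit+p\trel+p^2G\bigr).
$$

In both cases, the variable exceeds $e$ times the right side with probability at most $e^{-p}$.
\end{lemma}

\begin{proof}
Part (a) consists of the inequalities of Bernstein and Hoeffding. For (b), we use Talagrand's inequality, see \cite{BL}: a function $F$ of independent standard exponential variables $e_x$, with $\|\nabla F\|\le a$ and $\max|\partial_xF|\le b$, satisfies $\|F-\ME F\|_{L^p}\le C(a\sqrt p+bp)$. Write $\eta_x=\lfloor s_xe_x\rfloor$ with $s_x\le C$. The fractional part of $s_xe_x$ is independent of $\eta_x$. So $\eta-\ME\eta$ is the conditional mean of $(s_x(e_x-1))_x$ given $\eta$. By Jensen's inequality, it suffices to bound the moments of $F:=Q((s_x(e_x-1))_x)^{1/2}$. This function has $a\le C\sqrt{\trel}$, $b\le C\sqrt G$, and $\ME F^2\le C\thit$.
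\end{proof}

\begin{lemma}\label{lemma:geometry}
Suppose the degrees are bounded and $c\ell\le R\le C\ell$. Then $G\le C\ell$, $\|h-1\|^2=o(\ka)$, and $\sum_{x\in\CN}h_x^{-1}=o(\ka)$.
\end{lemma}

\begin{proof}
Let $L$ be the diameter, and let $\mathsf v(s)$ be the volume of a ball of radius $s$. We use the growth theorem of Tessera and Tointon \cite{TT}, see also \cite{TT2}, for $k=1,2$: in a vertex-transitive graph, $\mathsf v(s)\le cs^{k+1}$ implies $\mathsf v(s')\le C(s'/s)^k\mathsf v(s)$ for all $s'\ge s$. Consequently,
\begin{equation}\label{eq:volume}
\mathsf v(s)\ge c\min\bigl(s^{k+1},\,N(s/L)^k\bigr),\qquad1\le s\le L,\quad k=1,2.
\end{equation}
For $\MZ_L^2$, this is immediate without their theorem.

Let $M_s$ be the operator of averaging over balls of radius $s$. As in \cite{DSC}, $\|u-M_su\|^2\le Cs^2\CE(u)$. Indeed, join each pair at distance at most $s$ by a uniform geodesic, and apply Cauchy--Schwarz. By transitivity, the mean number of steps leaving any given vertex is at most $s\mathsf v(s)$. Taking $s=L$ gives $\trel\le CL^2$. Moreover, a unit eigenvector $u$ with eigenvalue at most $c/s^2$ has $\|M_su\|\ge1/2$, while the squared Hilbert--Schmidt norm of $M_s$ is $N/\mathsf v(s)$. Hence
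\begin{equation}\label{eq:count}
\#\{j\ge1:\ \la_j\le a\}\le CNa^{(k+1)/2}+C(L^2a)^{k/2},\qquad k=1,2.
\end{equation}

Since $\thit\ge n/2$, we have $L^2\ge c\trel\ge cN/\ell$, and so $N=o(L^3)$. By~\eqref{eq:volume} with $k=2$, we get $\mathsf v(L/4)\ge cN$. Using the distance to $o$ as a test function, we find $\trel\ge cL^2$. Summing~\eqref{eq:count} with $k=1$ over dyadic $a$ gives $\thit\le C(N\ell+L^2)$. As $R\to\infty$, this forces $G\le C\ell$.

Now fix $K\ge1$ and use $k=2$. At most $CK$ eigenvalues lie below $K\ga$, and
$$
\sum_{\la_j\ge K\ga}\la_j^{-2}\le C(NL+L^4/K)\le C(K^{-1}+o(1))\trel^2.
$$
With $K=1$, this gives $\|h-1\|^2=\|Z_o\|^2/G^2\le CN/R^2=o(\ka)$. For general $K$, the eigenvalues below $K\ga$ contribute at most $CK\trel/N=o(G)$ to each entry of $Z_o$. Since $Z_o>G/2$ on $\CN$, Chebyshev's inequality for the remaining part gives $|\CN|\le C(K^{-1}+o(1))N/R^2$. Thus $|\CN|=o(N/R^2)$. Finally, $h_x^{-1}\le2G\le CR$ on $\CN$.
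\end{proof}

\end{document}
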